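\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rk}{rk}
\newcommand{\bq}{/\!/}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fs}{\mathfrak s}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title[Positively curved biquotients]{Positively curved biquotients of arbitrary compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Berger's classification of positively curved normal homogeneous spaces to biquotients. Let $G$ be any compact connected Lie group, not necessarily simple, with a bi-invariant metric. We prove that a biquotient $G\bq U$ of positive sectional curvature is covered by a rank one symmetric space, a Wallach flag manifold, the Eschenburg flag, the Berger space $B^7$, an Eschenburg space or a Bazaikin space. For torus invariant metrics on $G$ the same holds, with the possible exception of biquotients of $Sp(2)$ and $Sp(3)$.

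\vspace{2mm}\noindent Key words and phrases: biquotients, Cheeger deformations, Hopf fibrations, normal homogeneous Riemannian manifolds, positive sectional curvature, Riemannian submersions, triality.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a compact connected Lie group. A closed subgroup $U\subset G\times G$ acts on it by $g\mapsto u_Lgu_R^{-1}$. We call the action \emph{free} if every element with a fixed point acts trivially. The orbit space $G\bq U$ is then a manifold, called a \emph{biquotient}. With the metric induced by a bi-invariant metric on $G$ it is a \emph{normal biquotient} \cite{W02}. More generally, a metric on $G\bq U$ is \emph{torus invariant} if it is induced by a $U$-invariant, left-invariant metric on $G$ which is right-invariant under a maximal torus.

Normal homogeneous spaces of positive sectional curvature were classified by M.~Berger \cite{Be}; see also \cite{W99}. V.N.~Berestovski\u\i\ and Yu.G.~Nikonorov \cite{BN} determined the generalized normal homogeneous metrics on spheres and projective spaces, and all of these are positively curved as well. Their spheres $(S^{2n+1},\xi_t)$ and $(S^{4n+3},\mu_t)$ with $t<1$ close to $1$ are not normal homogeneous, but they are normal biquotients, since they are Cheeger deformations \cite{Ch} of round spheres. So are the positively curved examples of N.~Wallach, S.~Aloff and N.~Wallach, J.-H.~Eschenburg and Ya.V.~Bazaikin \cite{Wa,AW,E82,E84,Ba}. It is natural to ask what else can be obtained from a bi-invariant metric in this way.

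For \emph{simple} $G$, Eschenburg \cite{E84} classified the even-dimensional biquotients with positively curved torus invariant metrics. In odd dimensions he treated groups of rank two, and R.~Bock treated groups $U$ of a special form; see \cite{Z09}. W.~Ziller \cite{Z07} describes the case of non-simple $G$ as wide open. Topologically, one can cancel every factor of $G$ on which $U$ is transitive \cite{To,KZ}. However, each such factor may remove planes of zero curvature, and their number is not bounded in terms of the dimension. They encode iterated Cheeger deformations and B.~Wilking's doubling \cite{W02}. We prove the following statements.

\begin{theorem}\label{T1}
Let $M$ be a normal biquotient of any compact connected Lie group, $\dim M\geq2$. If $M$ has positive sectional curvature, then its universal cover is diffeomorphic to a manifold from Table~1.
\end{theorem}

\begin{theorem}\label{T2}
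Let $M$ be a biquotient of any compact connected Lie group, $\dim M\geq 2$, with a positively curved torus invariant metric. Then its universal cover is diffeomorphic to a manifold from Table~1 or to a biquotient of $Sp(2)$ or $Sp(3)$. If $\dim M\geq20$, it is a rank one symmetric space or $F_4/Spin(8)$.
\end{theorem}

\begin{center}
{\bf Table 1. Positively curved biquotients}\\[2mm]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|l|l|}\hline
1&rank one symmetric spaces&$S^n$, $\C P^n$, $\HH P^n$, $\C aP^2$\\\hline
2&Wallach flags&$SU(3)/T^2$, $Sp(3)/Sp(1)^3$, $F_4/Spin(8)$\\\hline
3&Eschenburg flag&$SU(3)\bq T^2$\\\hline
4&Berger space&$B^7=Sp(2)/SU(2)$\\\hline
5&Eschenburg spaces&$SU(3)\bq S^1$\\\hline
6&Bazaikin spaces&$SU(5)\bq Sp(2)S^1=S^1\backslash SU(6)/Sp(3)$\\\hline
\end{tabular}
\end{center}

Rows 5 and 6 stand for all free actions of the indicated form, including the homogeneous ones. By the papers cited above, every manifold in rows 1--4 and infinitely many in each of rows 5 and 6 do occur.

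\begin{corollary}
No exotic sphere, and none of $S^2\times S^2$, $S^2\times S^3$, $S^3\times S^3$, is a positively curved normal biquotient.
\end{corollary}

Positively curved metrics on the Gromoll--Meyer sphere and on $S^3\times S^3$ have recently been obtained by perturbing normal biquotient metrics \cite{Ou,GFL}. The corollary shows that no choice of groups makes the perturbation unnecessary.

The paper is organized as follows. In Section 1 we translate the problem into a search for commuting covectors. Sections 2 and 3 supply such covectors in simple groups. In Section 4 we encode the factors of $G$ and $U$ by a graph and use flows on it to reduce to one simple group. Section 5 deals with all simple groups except $SU(2)$, $SU(3)$, $Sp(2)$, $Sp(3)$, which are left to Section 6.

We use the standard lists of transitive actions on spheres, projective spaces and quadrics \cite{On}, and of maximal connected subgroups \cite{Dy}. From now on all subgroups are closed and connected unless stated otherwise.

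\section{Presentations and planes of zero curvature}

We identify covectors with vectors by an $\Ad$-invariant inner product $\langle\cdot,\cdot\rangle$. Let $K$ be a subgroup of maximal rank in a simple group $S$; we allow $K=S$. Write $\fs=\fk\oplus\mathfrak m_1\oplus\dots\oplus\mathfrak m_l$ with irreducible $K$-modules $\mathfrak m_j$. \emph{Components} of a vector refer to this decomposition.

\begin{definition}
A commuting pair in $\fs$, or its span, is \emph{$K$-special} if one of the following holds:

(a) the pair is linearly dependent;

(b) it lies in $\fk$;

(c) its span has a basis $x,y$ such that $x\perp\fk$ and each component of $x$ commutes with all components of $x$ and $y$.
\end{definition}

For $K=S$ every commuting pair is special. If $(S,K)$ is symmetric, every commuting pair with $x\perp\fk$ is special. Take root vectors of pairwise strongly orthogonal roots, with respect to a maximal torus $T\subset K$. If they all lie in $\fk^\perp$, every plane in their span is special. A root vector in $\fk^\perp$ also forms a special pair with any strongly orthogonal root vector and with any element of $\mathfrak t$ that commutes with it. We use these facts without further comment.

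The next lemma is a form of Eschenburg's criteria for zero curvature \cite{E84,Z09}. As in \cite[Section 2]{BN}, it is convenient to work with the inverse of the metric.

\begin{lemma}\label{curv}
Let $(\cdot,\cdot)=\langle\Lambda^{-1}\cdot,\cdot\rangle$ be a left-invariant, right $K$-invariant metric on $S$. Let $x,y$ be $K$-special and $a=\Lambda x$, $b=\Lambda y$. Then $(R(b,a)a,b)=0$, and $(\nabla_aW,b)=0$ for every Killing field $W$ of $S\times K$.
\end{lemma}

\begin{proof}
Both expressions depend only on $a\wedge b$, so case (a) is trivial. For left-invariant fields $a=\Lambda x$, $b=\Lambda y$ we always have
$$2\nabla_ab=[a,b]+\Lambda[a,y]+\Lambda[b,x].$$
In case (b) the vectors $x,y,a,b$ lie in one Cartan subalgebra, and all their covariant derivatives vanish.

In case (c), $\Lambda$ is scalar on each $\mathfrak m_j$, so $[a,x]=[a,y]=0$ and $\nabla_aa=0$. Let $z$ be the $\fk$-component of $b$. Then $\Lambda[b,x]=[z,a]=[b,a]$, whence $\nabla_ab=0$ and $\nabla_ba=c:=[z,a]$. Thus $R(b,a)a=-\nabla_ac-\nabla_ca$. This vanishes, as one sees by differentiating $\nabla_aa=0$ along $\Ad(\exp tz)$.

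In both cases $(\nabla_aW,b)=a(W,b)$. This is zero for left-invariant $W$, and for right-invariant $W$ because $[a,y]=0$.
\end{proof}

Let $G=\prod G_i$ be a product of simply connected simple groups. Each factor has two \emph{ends}, the left and the right one. A covector at $g\in G$ is a family $X=(x_e)$ indexed by the ends, where $x_{\rm left}=\Ad(g_i)x_{\rm right}$ on each factor.

\begin{definition}
A \emph{presentation} of $B=G\bq U$ consists of such a group $G$, a compact connected group $U$ acting freely with finite kernel through homomorphisms $\rho_e$ at the ends, and subgroups $K_e\supset H_e:=\rho_e(U)$ of maximal rank in the corresponding factors. It is \emph{normal} if each $K_e$ is the whole factor. A covector is \emph{$U$-horizontal} if $\sum\pm\langle x_e,\rho_e(u)\rangle=0$ for all $u\in\mathfrak u$, with plus at the left ends and minus at the right ones. A \emph{flat} is a pair of independent horizontal covectors at one point which is $K_e$-special at every end.
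\end{definition}

Passing to finite covers, we always split acting groups into a torus and simply connected simple factors.

\begin{lemma}\label{pres}
The universal cover $B$ of the manifold $M$ in Theorem \ref{T2} has a presentation without flats. In Theorem \ref{T1} it can be taken normal.
\end{lemma}

\begin{proof}
Pass to the identity component of $U$ and to a finite cover of $G$ that splits into a torus and simply connected simple groups. Let $K$ be the identity component of the group of isometric right translations, and $Z$ its central torus. The inverse metric $\Lambda$ can mix different factors only on $\mathfrak z$. Let $\Lambda_0=\Lambda$ on $\mathfrak z^\perp$ and $\Lambda_0=\eps\,{\rm Id}$ on $\mathfrak z$, with small $\eps>0$. Give $Z$ the inverse metric $\Lambda-\Lambda_0$. Then $(G,\Lambda)=((G,\Lambda_0)\times Z)/Z$, so we may assume that $G$ has a product metric.

By Myers' theorem $\pi_1(M)$ is finite, so $U$ is transitive on the torus factor of $G$. Discard this factor and replace $U$ by the identity component of the stabilizer. This gives a presentation of $B$. A flat would extend to a pair of horizontal covectors on the whole product. By Lemma \ref{curv} both terms of O'Neill's formula would vanish on the corresponding plane.
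\end{proof}

\begin{lemma}\label{split}
Consider a presentation without flats and a splitting $G=G'\times G''$ such that $U$ is not transitive on $G'$. Then $U$ is transitive on $G''$. If $V$ is the stabilizer of a point of $G''$, then $B=G'\bq V$ and
\begin{equation}\label{rank}
\rk G'-1\leq\rk V\leq\rk G'.
\end{equation}
Moreover, there are no independent covectors $X,Y$ at a point of $G'$, special at all ends, such that $X$ is $U$-horizontal and $Y$ is $V$-horizontal.
\end{lemma}

\begin{proof}
Nonzero horizontal covectors supported on $G'$ and on $G''$ would form a flat. So $U$ is transitive on $G''$, and $V$ is connected because $G''$ is simply connected.

Choose maximal tori of the groups $K_e$ containing the images of a maximal torus of $U$, and a point that conjugates the two tori on each factor. At this point at least $\rk G-\rk U$ independent horizontal covectors are tangent to the tori. Hence $\rk G-\rk U\leq1$. This difference is determined by the rational homotopy groups of $B$, and it is nonnegative for free actions. This proves (\ref{rank}).

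Finally, $Y$ extends to a $U$-horizontal covector on $G$, and $X$ extends by zero. The resulting pair is dependent on $G''$, so it is a flat.
\end{proof}

Pairs as in Lemma \ref{split} will also be called flats. They do not depend on the structure of $G''$. With $V_e=\rho_e(V)$, we are led to the following notion.

\begin{definition}
A \emph{triple} in $S$ is a chain $V\subset H\subset K\subset S$ with $H\neq S$ and $\rk K=\rk S$. Let $P$ be a conjugacy class of abelian planes. The triple \emph{admits} $P$ \emph{along} a line if some $K$-special plane from $P$ is orthogonal to $\fv$ and contains this line, the line being orthogonal to $\fh$. It \emph{absorbs} $P$ if some $K$-special plane from $P$ is orthogonal to $\fh$.
\end{definition}

When $G'=S$, there is a flat if one end absorbs $P$ and the other admits it, or if both admit $P$ along lines that correspond under a conjugation of the planes.

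\section{Commuting vectors in the classical groups}

Let $S$ be $Spin(N)$ with $N\geq7$, or $SU(N)$ or $Sp(N)$ with $N\geq4$, acting on $\F^N$. For $W\subset\F^N$ let $\mathbb P(W)$ be the unit sphere if $\F=\R$, and the projective space otherwise. For $\F$-orthonormal $u,w$ we call $u\wedge w=uw^*-wu^*$ a \emph{simple} vector; we use this term for smaller $N$ too. It is orthogonal to $\fh$ exactly when $w$ is normal to the $H$-orbit of $u$ in $\mathbb P(\F^N)$.

Let $\Pi$ be the class of planes spanned by $E_1=u_1\wedge w_1$ and $E_2=u_2\wedge w_2$ with four $\F$-orthonormal vectors. We call the lines $\R(E_1\pm E_2)$ \emph{double}. Such a plane is spanned by root vectors of $\eps_1+\eps_2,\ \eps_1-\eps_2$ if $\F=\R$, and of $\eps_1-\eps_2,\ \eps_3-\eps_4$ otherwise. A proper subgroup is \emph{large} if it is transitive on $\mathbb P(\F^N)$, or on $\mathbb P(W)$ for an invariant hyperplane $W$.

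\begin{lemma}\label{two}
If $H\neq S$ is not large, then $\fh^\perp$ contains a plane from $\Pi$.
\end{lemma}

\begin{proof}
Let $\F^N=W\oplus W'$ be an invariant splitting. If both dimensions are at least 2, take $u_i\in W'$, $w_i\in W$. If $W'=\F u_1$, take $u_2\wedge w_2\perp\fh$ inside $W$, and then $w_1\in W$. So let $H$ be irreducible.

1) $\F=\R$. Suppose that the orbit of $u$ has codimension at least 3 in the sphere. It is connected with barycentre $0$, so it contains $u'\perp u$. Choose a normal vector $w'\perp u$ at $u'$, and then a normal vector $w\perp u',w'$ at $u$.

Suppose now that all orbits have codimension at most 2. If they had equal dimensions, $H$ would have rank one \cite[IV.6.2]{Br}, which is impossible for $N\geq7$. So $H$ has cohomogeneity one with two singular orbits of codimension 2. For $N\geq 7$ the list in \cite{HL} leaves only $SO(4)$ on the tangent space of $G_2/SO(4)$. Take the $u_i$ and the $w_i$ in the weight planes $(3,1)$ and $(1,-1)$. The sum and the difference of these weights are not roots.

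2) $\F=\C$. Now $H$ is semisimple. Orthonormal weight vectors give a simple vector in $\fh^\perp$ if the difference of their weights is not a root. This settles $H=SU(2)$, so assume $\rk H\geq 2$. If a nonzero weight is multiple, use its weight space and a Weyl conjugate. If $0$ is a weight, then two non-proportional roots $\alpha,\beta$ are weights; use the pairs $\pm\alpha$ and $\pm\beta$.

Otherwise join two weights when their weight vectors give a simple vector in $\fh^\perp$. The Weyl group acts on this graph without fixed vertices, and no extreme weight is isolated, since $H$ is not transitive. If there are no two disjoint edges, the edges form a triangle or there is only one. So there are at most three extreme weights and $\C^N=S^k\C^3$, $k\geq2$. But then $x^k,y^k$ and $z^k,x^{k-1}y$ give disjoint edges.

3) $\F=\HH$. If $\C^{2N}$ is reducible, then $H\subset U(N)$, and $\mathfrak u(N)^\perp$ contains a Cartan subalgebra. If $H=SU(2)$ is irreducible, use the pairs of weights $1,-3$ and $5,-7$. Otherwise there are extreme weight vectors $u,u'$ in orthogonal quaternionic lines.

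Let $\omega$ be the symplectic form. Twice an extreme weight is not a root, since $H\neq Sp(N)$. Hence $\omega(u,\fh_\C u)=0$ and $2\omega(\xi u,\eta u)=-\omega(u,[\xi,\eta]u)=0$. So $\fh_\C u$ is isotropic, and so is $\fh_\C u'$. The space $W=(\HH u+\HH u')^\perp$ is a sum of weight spaces. Therefore the vectors of $W$ normal at $u$ contain a complex space of dimension at least $N-2$, and likewise for $u'$. For $N\geq5$ we can choose $\HH$-orthogonal $w,w'$ in these spaces. For $N=4$ the representation is $\C^2\otimes\C^2\otimes\C^2$, and by isotropy each of the two quaternionic weight lines of $W$ meets both spaces.
\end{proof}

The groups $Sp(n)\subset SU(2n)$ and $U(m),\ Sp(n)Sp(1),\ Spin(9)\subset SO(N)$ will be called \emph{Hopf groups}. Such a group $H$ permutes the fibres of a Hopf fibration with symmetric base $H/H_F$, where $F$ is the span of a fibre. Write $\fh=\fh_F\oplus\mathfrak p$. Each $\gamma\in\mathfrak p$ maps $F$ to $F^\perp$ by a multiple of an isometry. (For $Spin(9)$, $\mathfrak p$ is the Clifford--Killing space $\mathfrak p_1$ of \cite[Section 7]{BN}.) By polarization, for a normalized $\gamma$ and an $\F$-orthonormal basis $u_j$ of $F$,
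\begin{equation}\label{hopf}
\text{all } E_j=u_j\wedge\gamma u_j \text{ have the same projection to $\fh$, and it lies in } \R\gamma .
\end{equation}

\begin{prop}\label{class}
Let $V\subset H\subset K$ be a triple with $V$ not large. Assume that $H$ is neither $G_2\subset SO(7)$ nor the irreducible $Spin(7)\subset SO(8)$.

1) If $H$ is large and reducible, the triple admits $\Pi$ along a simple line.

2) If $H$ is large and irreducible, it admits $\Pi$ along a double line.

3) If $H$ is not large, it absorbs $\Pi$.
\end{prop}

\begin{proof}
In 1) and 2) we replace $H$ by $K$ if $K\neq S$; this group is large of the same kind.

1) Let $\F^N=\F u_1\oplus W$. Take $y=u_2\wedge w_2\perp\fv$ inside $W$ and $x=u_1\wedge w_1$. If $K=U(m)\subset SO(2m+1)$, choose $w_1$ orthogonal to the complex span of $u_2,w_2$. Then the pair is special.

2) We may enlarge $H$ to a Hopf group. The group $V$ is not transitive on the base of the fibration, since it is not large. Take $\gamma$ normal to an orbit of $V$. By (\ref{hopf}), $E_1,E_2\perp\fv$ and $E_1-E_2\perp\fh$.

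3) For $K=S$ use Lemma \ref{two}. If $K$ is large, apply 1) or 2) to $H\subset K\subset K$. Otherwise $K$ preserves a splitting with both dimensions at least 2, or $K\subset Sp(1)U(N-1)$, or $K=U(N)\subset Sp(N)$. In each case two root vectors in $\fk^\perp$ span a plane from $\Pi$.
\end{proof}

\begin{lemma}\label{root}
Let $H\subset SO(N)$, $N\geq5$, have maximal torus $T_H$.

1) Suppose $H$ is not $SO(N)$, $SO(N-1)$, $G_2$ $(N=7,8)$ or the spinor $Spin(7)$ $(N=8,9)$. Then $\fh^\perp$ contains a long root plane of some maximal torus $T\supset T_H$.

2) If $N$ is odd and $H$ is not transitive on the sphere, the same holds for a short root plane.
\end{lemma}

\begin{proof}
1) Take an isotropic highest weight vector $u\in\C^N$. Its orbit $O$ in the quadric $Q^{N-2}$ is a complex submanifold, and $O\neq Q^{N-2}$ by assumption. The normal space is a $T_H$-submodule of $\{u,\bar u\}^\perp$. If it contains an isotropic weight vector $w$, the real and imaginary parts of the complex bivector formed by $u$ and $\bar w$ span the required plane.

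Otherwise it is a line of weight zero, and $O$ is a hypersurface, of degree $k$ say. The centre of $H$ is scalar on the span of $O$, so $H$ is semisimple. If $\lambda$ is the weight of $u$, the normal line in the tangent space of the quadric has weight both $-\lambda$ and $-k\lambda$. Hence $k=1$. So $H$ fixes a vector and is transitive on $Q^{N-3}$, which was excluded.

2) The orbit of a unit vector $e$ fixed by $T_H$ is even-dimensional. So its normal space in the sphere contains a $T_H$-invariant plane $E$. Take $e\wedge E$.
\end{proof}

\section{The groups $Spin(7)$, $Spin(8)$ and the exceptional groups}

In $\so(7)$ let $\Theta$ be the class of the plane spanned by $(1,0,0)$ and $(0,1,1)$. A proper subgroup is \emph{large for $\Theta$} if it is $G_2$ or contains $Spin(5)$.

In $\so(8)$ let $\Theta$ be the class of planes spanned by an orthogonal complex structure $J$ and a simple vector $e\wedge Je$. Such a plane is the complement of a Cartan subalgebra of $\mathfrak g_2$ in one of $\so(8)$, so $\Theta$ is invariant under triality. Number the 8-dimensional representations by $i=1,2,3$. Each has its own simple vectors and its own class $\Pi_i$, and a plane from $\Theta$ contains one simple line for each $i$. The complex structures in one representation are the simple vectors of the other two. A proper subgroup has \emph{class $i$} if it contains the standard $Spin(5)$ of the $i$-th representation. It is then transitive on the spheres of the other two representations only. Such subgroups are \emph{large for $\Theta$}. The remaining proper subgroups are transitive on none of the three spheres.

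\begin{prop}\label{spin}
A triple in $Spin(7)$ or $Spin(8)$ admits $\Theta$ if $V$ is not large for $\Theta$, and absorbs $\Theta$ if $H$ is not. The line may be taken as follows.

1) In $Spin(7)$: $\R(1,1,1)$ if $H=G_2$; a simple line if $H\neq G_2$ and $V\not\supset SO(4)$.

2) In $Spin(8)$: the $i$-th simple line if $H$ has class $i$.
\end{prop}

\begin{proof}
We enlarge $H$ to $K$ if $K\neq S$, and to a maximal subgroup otherwise. The claim on absorption then follows by taking the original $H$ for $V$.

1) If $H\subset SO(4)SO(3)$ or $H=U(3)$, use the roots $\eps_2$ and $\eps_1+\eps_3$. Let $H=SO(k)SO(7-k)$, $k=5,6$. By Lemma \ref{root} there is a long root vector $y\in\so(k)$ orthogonal to $\fv$, unless $k=5$ and $V\supset SO(4)$. Take $x=e_7\wedge a$ with $a\in\R^k\cap\ker y$. In the excluded case take $x=e_6\wedge e_1+e_7\wedge e_2$ and $y=e_5\wedge e_3$. If $H=G_2$, then $V$ is not transitive on $G_2/SU(3)$. So $\fv^\perp\cap\mathfrak g_2$ contains a short root vector. In a suitable Cartan subalgebra it is $y=(2,-1,-1)$, and $x=(1,1,1)\perp\mathfrak g_2$.

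2) Up to triality there are the following cases. If $H\subset SO(4)SO(4)$ or $H=U(3)U(1)$, three pairwise orthogonal roots lie outside $H$, and their span contains a plane from $\Theta$. Let $H=\Ad SU(3)$. The four mutually unbiased bases of $\C^3$ split $\mathfrak{su}(3)$ into four orthogonal abelian planes. Their simple vectors span a Cartan subalgebra of $\so(8)$ in $\fh^\perp$.

Finally, let $H=SO(k)SO(8-k)$, $k\leq3$. Take a complex structure $J\perp\fv$. If $k=2$, we can also require $J\perp\so(2)$, as $V\cdot SO(2)$ is not large. The compression of $J$ to $\R^k$ then has a null vector $e$, and $e\wedge Je\perp\fh$.
\end{proof}

For exceptional $S$ let $\Pi$ be spanned by root vectors $x_\alpha,x_\beta$ of two orthogonal roots. In $G_2$ and $F_4$ we take $\alpha$ short and $\beta$ long, and distinguish the line $\R x_\alpha$. In $E_r$ we distinguish $\R(x_\alpha+x_\beta)$, where $|x_\alpha|=|x_\beta|$. In $F_4$ we also need the class $\Pi'$ given by two orthogonal long roots; in it we distinguish a line of short root type. The \emph{large} subgroups are $SU(3)\subset G_2$, $F_4\subset E_6$, and $Spin(9),Spin(8),Spin(7),G_2\subset F_4$.

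\begin{prop}\label{exc}
A triple in an exceptional group with $V$ not large admits $\Pi$. A triple in $F_4$ with $V=G_2$ or $Spin(7)$ admits $\Pi$ or $\Pi'$. A triple in $F_4$ admits $\Pi'$ unless $V\subset Spin(9)$ and $\dim V>6$. In all cases the line is the distinguished one.
\end{prop}

\begin{proof}
Enlarge $H$ as in the previous proof and take $T\supset T_H$. Let $\Psi$ be the set of roots whose restrictions to $T_H$ are not roots of $H$. Their root planes lie in $\fh^\perp$.

1) $S=G_2$. If $H\subset SO(4)$ or $H$ is the principal $SO(3)$, then $\Psi$ contains an orthogonal pair. If $H=SU(3)$, take a simple $y\in\mathfrak{su}(3)$ orthogonal to $\fv$, and $x\in\fh^\perp=\C^3$ in its kernel.

2) $S=E_r$. For $H=Sp(4)\subset E_6$ the space $\fh^\perp$ contains a Cartan subalgebra. For $H=F_4$, the group $V$ is not transitive on $\C aP^2$, so $\fv^\perp\cap\mathfrak f_4$ contains a short root vector. It has the form $x_\alpha-x_\beta$ with $x_\alpha+x_\beta\perp\mathfrak f_4$.

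For the other $H$, suppose that $\Psi$ has no orthogonal pair. The Gram matrix of $m$ pairwise non-orthogonal, non-proportional roots has rank at least $m-1$ modulo 2. Hence $|\Psi|\leq2(r+1)\leq18$. Also, the complement of $\Psi$ contains a subsystem $A_5$, since the roots orthogonal to a given root contain one. By restriction we get six points in the root lattice of a simple factor of $H$ whose differences are roots. They are distinct modulo 2, so this factor has rank at least 3. By \cite{Dy}, $H$ has maximal rank or is $A_1F_4$, $G_2C_3\subset E_7$ or $G_2F_4\subset E_8$. In the first case $|\Psi|\geq32$. In the others $\fh^\perp=3\otimes26$, $7\otimes14$, $7\otimes26$, and $|\Psi|\geq48$. This is a contradiction.

3) $S=F_4$. If $H$ lies in $Sp(3)Sp(1)$, $SU(3)SU(3)$ or the principal $SO(3)$, then $\Psi$ contains three pairwise orthogonal long roots. If $H$ lies in $SO(3)G_2$, $Spin(7)Spin(2)$ or $Spin(6)Spin(3)$, then $\Psi$ contains $\eps_1\pm\eps_2$ and a short root orthogonal to $\eps_1-\eps_2$. In these cases both $\Pi$ and $\Pi'$ are absorbed.

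There remain $H=Spin(9)$ and $Spin(8)$. Let $y\in\fh\cap\fv^\perp$ be a long root vector, or a simple vector for one of the three representations of $Spin(8)$. It annihilates a vector $x$ in an irreducible summand of $\fh^\perp$, and $x,y$ span a plane from $\Pi$ or $\Pi'$, respectively. By Lemma \ref{root}, $y$ of the first kind exists if $V$ is not large. If it does not exist for $V=G_2$ or $Spin(7)$, then $V\subsetneq Spin(8)\subset H$, and $y$ of the second kind exists. The latter also exists if $\dim V\leq6$, because the projection of $\fv$ to $\so(8)$ cannot span a tangent space of $S^7$.
\end{proof}

We call $\Theta$ the \emph{main class} for $Spin(7)$ and $Spin(8)$, and $\Pi$ the main class for the other groups. Unless we say otherwise, ``large'' refers to the main class.

\begin{center}
{\bf Table 2. Simple factors $A$ of rank $\geq2$ of large subgroups}\\[2mm]
\renewcommand{\arraystretch}{1.25}
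\begin{tabular}{|l|p{0.62\linewidth}|}\hline
$S$&$A$\\\hline\hline
$SU(N)$, $N\geq4$&$SU(N-1)$, $Sp([N/2])$\\\hline
$Sp(N)$, $N\geq4$&$Sp(N-1)$\\\hline
$Spin(N)$, $N\geq9$&$Spin(N-1)$; $SU(m)$, $Sp(m/2)$, where $m=[N/2]$; $Spin(7)$ for $N=9$; $Spin(9)$ for $N=16,17$\\\hline
$Spin(7)$&$G_2$, $Spin(6)$, $Spin(5)$; for $\Pi$: $G_2$, $Spin(6)$, $SU(3)$\\\hline
$Spin(8)$&$Spin(7)$, $Spin(6)$, $Spin(5)$; for $\Pi_i$, $G_2$ occurs too\\\hline
$G_2$; $E_6$&$SU(3)$; $F_4$\\\hline
$F_4$&$Spin(9)$, $Spin(8)$, $Spin(7)$, $G_2$\\\hline
\end{tabular}
\end{center}

A large subgroup, in any of these senses, has exactly one such factor $A$. From the representations of $A$ of small dimension and from \cite{Dy} one reads off the following fact.

\smallskip
(I) \emph{Every nontrivial homomorphism $A\to S$ has Dynkin index one, that is, it maps a long coroot circle to a long coroot circle. The only exceptions are $Sp(2)\to SO(5)\subset SU(5)$ and the spin representation of $Spin(9)$ for $N=16,17$.}

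\section{Reduction to a simple group}

Assume $B\neq S^3$. Among the presentations of $B$ without flats (the normal ones, for Theorem \ref{T1}) fix one with minimal $\dim G$.

We need A.L.~Onishchik's theorem on factorizations \cite{On}. If a simple group $S$ is a product $H_LH_R$ of proper subgroups, then, after interchanging them, $H_L$ contains a normal subgroup $C$ such that $(S,C)$ is one of
\begin{equation}\label{oni}
(SU(2n),SU(2n-1)),\quad(Spin(2n),Spin(2n-1)),\ \ n\geq3,\quad(Spin(7),G_2),
\end{equation}
and a simple factor of $H_R$ is transitive on the sphere $S/C$. Here $H_L=C$ or $H_L=U(2n-1)$.

\begin{lemma}\label{moves}
No simple factor of $U$ acts

1) at just one end, surjectively;

2) at just two ends, which belong to different factors, surjectively at both;

3) at just one end, as the group $C$ in a factorization of that factor of $G$ by its two end groups.
\end{lemma}

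\begin{proof}
In 1), horizontal covectors vanish on the factor in question, and we delete it. In 2), the quotient of the two factors is one factor with the two remaining ends. In both cases a flat of the smaller presentation gives a flat of the original one.

In 3), write $S/C=D/D_0$, where $D$ is the transitive simple factor at the opposite end. The rest of $U$ acts on this sphere through the normalizer of $D_0$. Replace $S$ by $D$ and $C$ by $D_0$, and put $K_e=D$ at both ends. The normal homogeneous sphere $D/D_0$ is positively curved \cite{Be}, so a flat of the new presentation is dependent on $D$. It lifts to a pair which is dependent on $S$, hence to a flat. Each case contradicts minimality.
\end{proof}

For a simple group $S$ we form a graph. Its vertices are the factors of $U$ isomorphic to $S$, and its edges are the factors of $G$ isomorphic to $S$. An end is attached to a vertex if that vertex acts there; nothing else can then act at this end. The other ends are \emph{free}, and at them $H_e\neq S$.

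Suppose that a component with at least one vertex is a tree. Identify its vertices and edges with $S$ so that all attaching homomorphisms are the identity. Let $P\subset\fs$ be abelian, and at every free end choose a conjugation of $P$ onto a subspace $P_e$. These conjugations determine a point of the product of the edges. Any family $z_e\in P$, indexed by the free ends and with $\sum z_e=0$, extends uniquely to a $P$-valued flow on the tree. This flow is a covector at our point. It annihilates the vertex groups, and its component at a free end is, up to sign, the image of $z_e$ in $P_e$.

\begin{lemma}\label{nonfree}
Let $G'$ in Lemma \ref{split} be one factor with two free ends, or a tree. Then the groups $V_e$ at the free ends are not all large, in any of the senses above.
\end{lemma}

\begin{proof}
Let $A_e$ be the factor of $V$ from Table 2 at the end $e$. If it acts at another free end $e'$, then $A_e=A_{e'}$. Take a long coroot circle in each of these factors and in each vertex. By (I), their diagonal acts by conjugate non-central circles at the two ends of each edge. So it has a fixed point and acts nontrivially. For $Spin(16)$ and $Spin(17)$ use instead circles with weights $(1,1,1,1,0,0,0,0)$, which exist in every large subgroup.
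\end{proof}

From now on $S$ is a factor of $G$ of maximal dimension.

\begin{prop}\label{top}
The graph of $S$ has no vertices.
\end{prop}

\begin{proof}
Consider a component with $v>0$ vertices, $m$ edges and $f$ free ends. Its vertices act nowhere else. We have $f\geq1$, since otherwise long coroot circles in the vertices would give a fixed point. By Lemma \ref{moves} all valences are at least 3, so $2m\geq3v+f$.

Let $S$ be $SU(2)$, $SU(3)$, $Sp(2)$ or $Sp(3)$. Every proper subalgebra is orthogonal to a simple vector. Choose one at each free end, any simple vector at each vertex, and a point matching these vectors along the edges. At least $m-v$ independent horizontal covectors have components proportional to the chosen vectors. Hence $m-v\leq1$, so $v=f=1$ and there is a loop. Apply Lemma \ref{split} to the loop. The group $V$ acts on it by conjugation, possibly twisted by an outer automorphism of $SU(3)$. All involutions of $SU(3)$ are conjugate, so in either case freeness forces $V$ to be trivial. By (\ref{rank}), $B=S^3$, which was excluded.

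For the other $S$, every diagram automorphism fixes an abelian plane. Sending this plane around a cycle would give a flat. So the component is a tree with $f\geq3$. Let $P$ be a plane of the main class. By Propositions \ref{class}--\ref{exc} with trivial $V$, each free end has a line $L_e\subset P$ that can be conjugated into $\fh_e^\perp$. The flows with $z_e\in L_e$ are horizontal and form a space of dimension at least $f-2$. Two of them are dependent at every free end. Hence $f=3$, and Lemma \ref{split} applies to the tree.

By Lemma \ref{nonfree} some $V_{e_0}$ is not large. Choose $P_{e_0}$ and $L_{e_0}$ anew so that the triple at $e_0$ admits this plane along this line. There is still a nonzero flow $X$ with all $z_e\in L_e$. If we drop the condition at $e_0$, the flows remain $V$-horizontal and form a space of dimension at least 2. This gives a flat.
\end{proof}

\begin{lemma}\label{eight}
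A factor $Spin(8)$ of $G$ cannot have end groups of different classes such that each end is of one of the following kinds:

(a) its group is not $Spin(7)$;

(b) its group is a factor $Spin(7)$ of $U$ acting at exactly one other end, which belongs to a factor $Spin(7)$ of $G$ whose opposite end is free.
\end{lemma}

\begin{proof}
The \emph{outer end} of a side is the end itself in case (a), and the free end of $Spin(7)$ in case (b). In case (b) a covector on $Spin(8)$ is continued to $Spin(7)$ by orthogonal projection.

The side of class $i$ absorbs a class $P\in\{\Pi_i,\Theta\}$. In case (a) it absorbs $\Pi_i$ by Proposition \ref{class}. In case (b), planes from $\Pi_i$ and $\Theta$ can be spanned by a vector orthogonal to $\so(7)$ and by a vector $(1,0,0)$, respectively $(1,1,1)$, of $\so(7)$. The outer group is intransitive on $S^6$ or on $S^7$, so it is orthogonal to a vector of one of these two kinds.

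The side of class $j\neq i$ admits either $P$, provided its outer group $V_e$ is not large. In case (a) use Propositions \ref{class} and \ref{spin}. In case (b) with $P=\Theta$, take $(1,1,1)\perp\fv_e$. In case (b) with $P=\Pi_i$, the plane is spanned by $(1,\pm1,0,0)$ and $(0,0,1,1)$ in the $j$-th representation. Dropping the first coordinate maps it isomorphically onto a plane of the class $\Theta$ in $\so(7)$, and Proposition \ref{spin} applies.

Taking trivial $V_e$, we see that $U$ is not transitive on the factors involved. With $V$ from Lemma \ref{split}, both outer groups must be large. The proof of Lemma \ref{nonfree} now gives a contradiction.
\end{proof}

\begin{prop}\label{red}
One of the following holds.

{\rm Case I.} Some factor $G'\cong S$ has proper end groups with $S\neq H_LH_R$.

{\rm Case II.} $U$ is not transitive on a subproduct $G'=C\times S$, with $(S,C)$ from (\ref{oni}) and $S\neq Spin(8)$. A factor $C$ of $U$ acts exactly at the right end of $C$ and at the left end of $S$. The left end of $C$ is free, and the group $V_R$ at the right end of $S$ is large.
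\end{prop}

\begin{proof}
If Case I fails, every factor isomorphic to $S$ is factorized by its end groups. Take the corresponding factor $C$ of $U$ for one of them, and its component in the graph of $C$. As before, this is a tree. A simple group properly containing $C$ and of dimension at most $\dim S$ is isomorphic to $S$. So outside the tree its vertices act only on factors $S$. We attach those factors to the tree as \emph{additional edges}.

No additional edge is attached at both ends. Indeed, then $S=Spin(8)$. All embeddings of $G_2$ in $Spin(8)$ are conjugate, so a Cartan subalgebra of $\mathfrak g_2$ could be sent around the cycle. The enlarged graph is thus a tree. By Lemma \ref{moves} it has $f\geq2$ free ends.

At the attached end of an additional edge, a plane of the main class of $S$ has a basis $p,w$ with $p\perp\fh_L$ and $w\in\mathfrak c$. Here $w=(1,1,1)$ for $C=Spin(7)$, $w$ is a short root vector for $C=G_2$, and $w$ is simple in the other cases. If $V_e$ at the free end of this edge is not large, in particular if it is trivial, that end admits the plane along some line. This line is not $\R p$, because $S=H_LH_R$. Two consequences follow.

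First, an additional edge can carry any flow with values in $\R w$, the covector being orthogonal to $\fh_e$ at the free end. Secondly, suppose that the tree carries a nonzero horizontal flow $X$ of this kind, and define $V$ by Lemma \ref{split}. Then $V_e$ is large at the free end of every additional edge. Otherwise we could use the admitted plane there, and $X$ would form a flat with the covector $Y=p$ supported on this edge.

Let $C\neq Spin(7)$. Every proper subalgebra of $\mathfrak c$ is orthogonal to a conjugate of $w$. So the horizontal flows with values in $\R w$ form a space of dimension $f-1$, whence $f=2$. If both free ends lay on additional edges, the proof of Lemma \ref{nonfree} would give a contradiction. By Lemma \ref{moves} we are in Case II, after inverting factors if necessary.

Let $C=Spin(7)$. If $f\geq3$, repeat the proof of Proposition \ref{top} with $P$ from $\Theta$ and $L_e=\R w$ on additional edges. We get $f=3$ with all $V_e$ large, which is impossible. Two additional edges with $f=2$ are excluded as above. So every end $Spin(7)$ of a factor $S$ is of kind (b) in Lemma \ref{eight}, and that lemma gives a contradiction.
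\end{proof}

In Case II we remove the factor $C$ from $V$ and call the free end of $C$ the left end. In both cases $B=S\bq V$ and $\rk S-1\leq\rk V\leq\rk S$.

\section{Biquotients with a large subgroup}

In this section $S\neq SU(2),SU(3),Sp(2),Sp(3)$.

\begin{lemma}\label{oneside}
If $V_R$ is large, in any of the senses above, then the corresponding factor $A$ of $V$ acts trivially on the left.
\end{lemma}

\begin{proof}
Otherwise (I) gives a fixed point of a long coroot circle, except in two cases. The first is $Sp(2)$ acting on $SU(5)$ through its representations of dimensions 5 and 4. Here an element of order 5 has all fifth roots of unity as eigenvalues on both sides.

The second is $Spin(9)$ acting by the vector representation on the left and the spin representation on the right. The rest of $V$ has rank at least 3 and acts only on the left, on a space of dimension at most 8. It contains an element acting on $\R^N$ as an involution with a 4-dimensional $(-1)$-eigenspace. Multiply it by the involution in a long coroot circle of $Spin(9)$. The product has an 8-dimensional $(-1)$-eigenspace on both sides, so it has a fixed point.
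\end{proof}

\begin{prop}\label{large}
After interchanging the ends, $V_R$ is large. If $S=Spin(7)$ or $Spin(8)$, then $S/A$ is a sphere.
\end{prop}

\begin{proof}
Consider Case I with $S\neq Spin(7),Spin(8)$. If neither $V_L$ nor $V_R$ is large, Propositions \ref{class} and \ref{exc} give a flat, unless $H_L$ and $H_R$ are large subgroups of a classical group, one reducible and one irreducible. But then $S=H_LH_R$.

Let $S=Spin(7)$ in Case I. If $H_R=G_2$, then $H_L\not\supset Spin(5)$, and Proposition \ref{spin} gives a flat unless $V_L$ or $V_R$ is $G_2$. If neither end group is $G_2$, Proposition \ref{class} shows that, say, $V_R$ is $Spin(6)$, $SU(3)$ or $U(3)$. In the last two cases both ends admit $\Theta$ along a simple line, unless $V_L\supset SO(4)$. In that case long coroot circles on the left and in $SU(3)$ contradict freeness.

Let $S=Spin(8)$. By Lemma \ref{eight}, $H_L$ and $H_R$ do not have different classes. So both are intransitive on the $i$-th sphere for some $i$. Proposition \ref{class} for $\Pi_i$ shows that, say, $V_R$ is $Spin(7)$ or $G_2$. If $V_R=G_2$, then $V_L$ is not large by Lemma \ref{nonfree}, and both ends admit $\Theta$ along the $i$-th simple line.

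In Case II we only have to exclude $S=Spin(7)$, $A=Spin(5)$. The right end then admits $\Pi$ along a simple line. The plane spanned by $(1,0,0)$ and $(0,1,0)$ projects isomorphically onto a Cartan subalgebra of $\mathfrak g_2$, and its simple lines go to short root lines. Proposition \ref{exc} at the left end gives a flat, unless $V_L=SU(3)$. The latter contradicts freeness, as in Lemma \ref{nonfree}.
\end{proof}

\begin{prop}\label{final}
$B$ belongs to Table 1.
\end{prop}

\begin{proof}
Write $V=A\times V'$. Then $V'$ acts freely on $S/A$. An element of $V'$ acting only on the left, and non-centrally, cannot be conjugate into $A$. We go through Table 2.

1) If $S/A$ is a sphere, then $V'$ acts on it linearly. So $B$ is the sphere or the base of a complex or quaternionic Hopf fibration. For $Spin(9),Spin(8)\subset F_4$ we have $V=A$ by (\ref{rank}).

2) $A=F_4\subset E_6$. Here $V'$ acts only on the left and is nontrivial by (\ref{rank}). But every involution of $E_6$ is conjugate into $F_4$.

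3) $A=Sp(n)\subset SU(N)$, $N\geq5$. Every involution is conjugate into $A$. If $N=2n$, then $V'$ acts only on the left and at most one involution is central. If $N=2n+1$, then $V'$ acts on the right through a circle and no involution is central. In both cases $\rk V'\leq1$. By (\ref{rank}), $N=5$ or $6$ and $\rk V'=1$. A subgroup $SU(2)$ or $SO(3)$ has symmetric weights, so its circle is conjugate into $A$. Hence $V'=S^1$, and $B$ is a Bazaikin space.

4) $A=G_2$ or $Spin(7)$ in $F_4$. The group $V_L$ is not large. So Proposition \ref{exc} gives a flat unless $V_L\subset Spin(9)$ and $\dim V_L>6$. In a maximal torus of $Spin(9)$, all involutions except the three in the centre of $Spin(8)$ lie in long coroot circles, and so are conjugate into $A$. Thus $\rk V_L\leq2$. Every subgroup $Sp(2)$ has index one. In $SU(3)$ and $G_2$ the three involutions of a maximal torus are conjugate, whereas one of our three is central in $Spin(9)$. So $V_L$ is not simple of rank 2, and $\dim V_L\leq6$.

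5) $S=Spin(N)$, $N\geq9$, and $A$ is $SU(m)$, $Sp(m/2)$ or $Spin(9)$, transitive on $S^{2m-1}$, where $m=[N/2]$. Choose a Hopf group $H'\subset SO(2m)$ containing $V_R$, and containing $H_R$ if $N$ is even. If $K_R=U(m)$, take $H'=K_R$. By (\ref{hopf}) there are simple vectors $E_1,\dots,E_4$ on orthogonal planes with $E_1-E_2,\ E_3-E_4\perp\fh'$. For $Spin(9)$ there are eight of them, with equal projections to $\fh'$. Put
$$y=E_3-E_4,\qquad\text{or}\qquad y=\sum_{j=3}^8c_jE_j,\quad\sum c_j=0,\quad\text{if }A=Spin(9).$$
For even $N$ put $x=E_1-E_2$. For odd $N$ the group $H_R$ fixes a vector $e_0$; put $x=e_0\wedge a$ with $a$ in the plane of $E_1$. This pair is special at the right end, $x\perp\fh_R$ and $y\perp\fv_R$.

In Case II we place the pair at the left end of $S$ so that the vector fixed by $C$ lies in the plane of $E_1$. It then projects to $(-E_2,y)$ in $\mathfrak c$. So in all cases the left end lies in a group $Spin(N')$ with $N'\geq9$, where $x$ has to be a long root vector if $N'$ is even and a short one if $N'$ is odd. For even $N'$ we have $H_L\neq Spin(N'-1)$, since we are in Case I. Apply Lemma \ref{root} to $H_L$, or to $K_L$ if it is proper. We get such an $x$, for a maximal torus $T$ containing a maximal torus of $V_L$. The coordinate planes not used by $x$ carry a root system $D_k$, $k\geq3$. It remains to find in it a vector of the type of $y$ orthogonal to $\fv_L$.

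If $A=Spin(9)$, then $k\geq6$ and $\rk V_L\leq4$, while the coefficients $c_j$ range over a 5-dimensional space. So we can take a nonzero $y\in\mathfrak t$.

Otherwise every non-central involution of $Spin(N)$ is conjugate into $A$. A simple factor of $V'$ of rank at least 2 would act only on the left and contain such an involution. So there is no such factor, and three roots of $D_k$ with zero sum cannot all restrict to roots of $V_L$. A root vector of one of them serves as $y$. Thus case 5) always gives a flat.
\end{proof}

\section{The groups $SU(2)$, $SU(3)$, $Sp(2)$ and $Sp(3)$}

These groups occur only in Case I. For $SU(2)$ we get $B=S^2$.

\begin{prop}\label{su3}
If $S=SU(3)$, then $B$ belongs to Table 1.
\end{prop}

\begin{proof}
If $V$ is a circle, $B$ is an Eschenburg space. If $V=T^2$, it is one of the two flags, by the classification of free torus actions \cite{E84,Z09}. A factor $SU(2)$ of $V$ acts on one side only, since an element of order 3 has the same eigenvalues in both nontrivial representations. If it is standard, $B$ is $S^5$ or $\C P^2$. If it acts as $SO(3)$, then $V$ has no other factor, because all involutions are conjugate. That end absorbs a Cartan subalgebra. The other end admits it: take a simple $x\perp\fh$, which is a root vector in $\fk^\perp$ if $K\neq S$, and $y$ commuting with it.
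\end{proof}

Theorem \ref{T2} follows from Lemma \ref{pres} and Propositions \ref{red}, \ref{final}, \ref{su3}, since $\dim Sp(3)\bq V\leq19$ by (\ref{rank}). In the rest of this section the presentation is normal, so every commuting pair is special.

\begin{prop}\label{sp2}
If $S=Sp(2)=Spin(5)$, then $B$ belongs to Table 1.
\end{prop}

\begin{proof}
A factor $SU(2)$ of $V$ acts on a side with weights $(1,0)$, $(1,1)$ or $(3,1)$, or trivially. If some factor acts on one side only, with weights $(1,0)$, then $B$ is $S^7$, $\C P^3$ or $S^4$. If it does so with weights $(3,1)$, then $B=B^7$. Indeed, a circle in $SO(5)$ with coprime weights $a\geq b\geq0$ meets a conjugate of the circle with weights $(2,1)$ in a group of order $2a+b\geq2$. Assume that neither case occurs.

Suppose that no factor $SU(2)$ acts on both sides. We claim that each end admits a Cartan subalgebra along a simple line of $\so(5)$. If $H\subset SO(3)SO(2)$, it is absorbed. If $H\subset SO(4)$, the group $V_e$ is not transitive on $S^3$, and we argue as in Proposition \ref{class}. If $H$ lies in the irreducible $SO(3)$, then $\dim V_e\leq1$; take any simple $x\perp\fh$ and $y\in\so(\ker x)$ orthogonal to $\fv_e$. So there is a flat.

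If a factor $A$ acts on both sides, elements of orders 3 and 4 show that its weights are $(1,1)$ and $(1,0)$. This is the action of D.~Gromoll and W.~Meyer \cite{GM}. Here $V=A$ or $A\times S^1$. On the left, $A$ acts as $SO(3)$ on the span of $e_1,e_2,e_3$, and $H_L$ is $SO(3)SO(2)$ or fixes $e_5$. Put
$$x=e_5\wedge e_1,\qquad y=e_2\wedge(\tfrac12e_3+\tfrac{\sqrt3}2e_4).$$
On the right $H_R\subset SO(4)$. Take a simple $y\in\so(4)$ and $x=e_5\wedge a$ with $a\in\R^4\cap\ker y$. The projections of $y$ to the two ideals of $\so(4)$ have fixed lengths and arbitrary directions. The group $A$ rotates twice as fast on the left as on the right, so its two moments have equal lengths. Choose the first projection to make them equal, and the second orthogonal to the circle. This is a flat.
\end{proof}

\begin{prop}\label{sp3}
If $S=Sp(3)$, then $B$ belongs to Table 1.
\end{prop}

\begin{proof}
For imaginary unit quaternions $r_i$, the matrix $y=\diag(tr_1,r_2,r_3)$ commutes with a simple vector $x$ supported at the places $(2,3)$ and $(3,2)$. The conjugacy class of this pair depends only on $t\geq 0$; we call it \emph{type $t$}. Type $\infty$ means $y=\diag(r_1,0,0)$. An end \emph{has} type $t$ if there is such a pair with $x\perp\fh$, $y\perp\fv_e$.

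The maximal subgroups are $U(3)$, $Sp(1)SO(3)$, the irreducible $SU(2)$ and $Sp(2)Sp(1)$. For the first three, with suitable numbering, the root planes of $2\eps_1$, $2\eps_2$, $\eps_1+\eps_3$ lie in $\fh^\perp$, so the end has types $0$ and $\infty$. If $H\subset Sp(2)Sp(1)$, Lemma \ref{root} for $\so(5)$ gives type $\infty$, unless $V_e$ projects onto $Sp(2)$ or onto $Sp(1)^2\subset Sp(2)$. A factor $Sp(2)$ always has index one, so it acts on one side only, and then $B$ is $S^{11}$, $\C P^5$ or $\HH P^2$.

We may therefore assume that $H_R\subset Sp(2)Sp(1)$ and that two factors $A_1,A_2$ of $V$ act on the right on the first two quaternionic lines. Let $\Delta=\{\diag(q,q,q)\}$, and let $a,b$ run over maximal circles of $A_1,A_2$.

By \cite{E84,Z09}, a free action of a 3-torus on $Sp(3)$ is one-sided or equivalent to one of
$$\bigl((1,1,z);(w_1,w_2,\bar w_1\bar w_2)\bigr),\qquad\bigl((z,z,z);(w_1,w_2,1)\bigr).$$
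So for $\rk V=3$ either $B=Sp(3)/Sp(1)^3$, or we are in case (i) below.

For $\rk V=2$ we have $V=A_1\times A_2$; such actions were classified in \cite{DDRW}, and we recall the check. The right side is $(a,b,1)$ or $(a,b,b)$. On the left, a single factor can act with exponents
$$(1,0,0),\ (1,1,0),\ (1,1,1),\ (2,2,0),\ (3,1,0),\ (3,1,1),\ (5,3,1).$$
Both factors can act as $(a,b,1)$, $(a,b,b)$, $(a,b,b^3)$ or $(a,ab^2,ab^{-2})$, up to exchanging $a$ and $b$. Substituting roots of unity of orders 1, 3 and 4 shows that freeness leaves only the following cases.

(i) $V_R\subset Sp(1)^2U(1)$ and $V_L\subset\Delta$.

(ii) The right side is $(a,b,b)$, and the left side is $(1,1,1)$, $(b,1,1)$, $(a,a,1)$ or $(a^2,a^2,1)$.

In (i) both ends have type 1. On the right take $y=\diag(-r,r,r)$ in the basis $(e_1-e_2)/\sqrt2$, $(e_1+e_2)/\sqrt2$, $e_3$, with $r\perp\mathfrak u(1)$. On the left, if $\dim V_L\leq1$, fix a simple $x\perp\fh_L$. The corresponding vectors $y$ form a connected set, symmetric about zero, so one of them is orthogonal to $\fv_L$. If $V_L=\Delta$, then $H_L$ lies in $\Delta\cdot SO(3)$ or in a real conjugate of $Sp(2)Sp(1)$. Take $r_1+r_2+r_3=0$, and let the entries of $x$ be $r_2+r_3$. They are imaginary, so $x\perp\fh_L$.

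In (ii) we use type 0. On the right, $y=\diag(0,r_2,r_3)$ has zero $A_1$-moment, and its $A_2$-moment $r_2+r_3$ is an arbitrary vector of length at most 2. So it suffices to find on the left a pair of type 0 with $x\perp\fh_L$ and $y$ orthogonal to the image of $A_1$; its $A_2$-moment has length at most 1. This is trivial in the first two cases. In the last case $V_L=SO(3)$ does not lie in $Sp(2)Sp(1)$, so the end has type 0. There remains $(a,a,1)$ with $H_L\subset Sp(2)Sp(1)$. If $A_1$ acts on the line of $Sp(1)$, take $y=\diag(0,r,-r)$, where $A_1$ acts on the last two lines. Otherwise take a long root vector in $\mathfrak{sp}(2)\cap\fv_L^\perp$, given by Lemma \ref{root}, and add a vector of $\mathfrak{sp}(1)$ of the same length. Thus both (i) and (ii) give flats.
\end{proof}

This completes the proof of Theorem \ref{T1}. The corollary follows by inspection of Table 1.

\section*{The conclusion}

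Every exclusion above produces an explicit plane of zero curvature. So a simply connected normal biquotient outside Table 1 has such a plane, however many Cheeger deformations are built into its presentation. In particular, the almost positively curved metrics of \cite{W02} on such manifolds cannot be made positively curved within this class.

Two questions are not settled here. We have not determined exactly which parameters in rows 5 and 6 of Table 1 occur. Also, the pairs in Propositions \ref{sp2} and \ref{sp3} need not be special for smaller groups $K_e$. For this reason Theorem \ref{T2} leaves open the torus invariant presentations that reduce to $Sp(2)$ or $Sp(3)$.

\begin{thebibliography}{99}

\bibitem{AW} S.~Aloff, N.~Wallach, An infinite family of distinct 7-manifolds admitting positively curved Riemannian structures, Bull. Amer. Math. Soc. 81 (1975), 93--97.

\bibitem{Ba} Ya.V.~Bazaikin, On a certain family of closed 13-dimensional Riemannian manifolds of positive curvature, Siberian Math. J. 37 (1996), no.~6.

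\bibitem{BN} V.N.~Berestovski\u\i, Yu.G.~Nikonorov, Generalized normal homogeneous Riemannian metrics on spheres and projective spaces, Ann. Global Anal. Geom. 45 (2014), 167--196.

\bibitem{Be} M.~Berger, Les vari\'et\'es riemanniennes homog\`enes normales simplement connexes \`a courbure strictement positive, Ann. Scuola Norm. Sup. Pisa 15 (1961), 179--246.

\bibitem{Br} G.E.~Bredon, Introduction to compact transformation groups, Academic Press, 1972.

\bibitem{Ch} J.~Cheeger, Some examples of manifolds of nonnegative curvature, J. Differential Geom. 8 (1973), 623--628.

\bibitem{DDRW} J.~DeVito, R.~DeYeso, M.~Ruddy, P.~Wesner, The classification and curvature of biquotients of the form $Sp(3)\bq Sp(1)^2$, arXiv:1404.1639.

\bibitem{Dy} E.B.~Dynkin, Semisimple subalgebras of semisimple Lie algebras; Maximal subgroups of the classical groups, Amer. Math. Soc. Transl. (2) 6 (1957), 111--378.

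\bibitem{E82} J.-H.~Eschenburg, New examples of manifolds with strictly positive curvature, Invent. Math. 66 (1982), 469--480.

\bibitem{E84} J.-H.~Eschenburg, Freie isometrische Aktionen auf kompakten Lie-Gruppen mit positiv gekr\"ummten Orbitr\"aumen, Schriftenreihe Math. Inst. Univ. M\"unster 32, 1984.

\bibitem{GM} D.~Gromoll, W.~Meyer, An exotic sphere with nonnegative sectional curvature, Ann. of Math. 100 (1974), 401--406.

\bibitem{GFL} S.~Guo, E.X.~Fang, J.~Lu, A metric with positive sectional curvature on $S^3\times S^3$, arXiv:2609.11980.

\bibitem{HL} W.-Y.~Hsiang, H.B.~Lawson, Minimal submanifolds of low cohomogeneity, J. Differential Geom. 5 (1971), 1--38.

\bibitem{KZ} V.~Kapovitch, W.~Ziller, Biquotients with singly generated rational cohomology, Geom. Dedicata 104 (2004), 149--160.

\bibitem{On} A.L.~Onishchik, Topology of transitive transformation groups, Johann Ambrosius Barth, 1994.

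\bibitem{Ou} Z.~Ouyang, A positively curved metric on the Gromoll--Meyer sphere, arXiv:2609.11484.

\bibitem{To} B.~Totaro, Cheeger manifolds and the classification of biquotients, J. Differential Geom. 61 (2002), 397--451.

\bibitem{Wa} N.~Wallach, Compact homogeneous Riemannian manifolds with strictly positive curvature, Ann. of Math. 96 (1972), 277--295.

\bibitem{W99} B.~Wilking, The normal homogeneous space $(SU(3)\times SO(3))/U^\bullet(2)$ has positive sectional curvature, Proc. Amer. Math. Soc. 127 (1999), 1191--1194.

\bibitem{W02} B.~Wilking, Manifolds with positive sectional curvature almost everywhere, Invent. Math. 148 (2002), 117--141.

\bibitem{Z07} W.~Ziller, Examples of Riemannian manifolds with non-negative sectional curvature, arXiv:math/0701389.

\bibitem{Z09} W.~Ziller, On Eschenburg's Habilitation on biquotients, arXiv:0909.0167.

\end{thebibliography}

\end{document}
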